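# ANALYTIC COHOMOLOGY IN A C\*-ALGEBRA

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Let $X$ be a separable C\*-algebra, a separable JB\*-triple, or a separable predual of a von Neumann algebra. We prove Cartan's Theorems A and B for cohesive sheaves over every pseudoconvex open subset of $X$, and solve the Levi problem in $X$. In particular, Theorems A and B hold on every bounded symmetric domain in a separable Banach space. No approximation property is assumed. Its place is taken by an inequality for holomorphic martingales, which we prove in all C\*-algebras with an absolute constant.

MSC 2020: 32L20, 32T05, 46G20, 46L05.

Key words: analytic cohomology, Levi problem, C\*-algebras, bounded symmetric domains.

## 1. INTRODUCTION.

Theorems A and B of Cartan and Serre reached Banach spaces through the work of Lempert and Patyi. Patyi [P1] proved them for (S)-sheaves, and Lempert and Patyi [LP] for the closely related cohesive sheaves, in spaces with an unconditional basis. (We recall the definitions in § 8.) The strongest earlier result known to us is the following.

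**Theorem 1.1.** (Lempert–Patyi [LP], Patyi [P3]) *Let $X$ be a Banach space with a Schauder basis, and $\Omega\subset X$ pseudoconvex open. Every cohesive sheaf over $\Omega$ is acyclic and has a complete resolution.*

Passing to direct summands covers the separable spaces with the bounded approximation property. This is also the scope of the solution of the Levi problem by Gruman–Kiselman [GK] and Noverraz [N]. The proofs use uniformly bounded finite rank operators to reduce to finitely many variables. Whether Theorems A and B hold in other separable spaces is left open in [LP].

Operator algebras are a basic source of infinite dimensional complex manifolds, and they need not have such operators. By Szankowski's theorem [S] on $B(\ell_2)$, there are separable C\*-algebras without even the approximation property. The reduced C\*-algebra of $\mathrm{SL}_3(\mathbb Z)$ is one of them [R]. Our main theorem treats all these spaces.

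**Theorem 1.2.** *Let $X$ be a separable Banach space that is a C\*-algebra, a JB\*-triple, or the predual of a von Neumann algebra. Let $\Omega\subset X$ be pseudoconvex open.*

(a) *Every cohesive sheaf $S\to\Omega$ has a complete resolution over $\Omega$.*

(b) *$H^q(\Omega,S)=0$ for every such $S$ and all $q\ge1$. In particular, $H^q(\Omega,\mathcal O)=0$.*

(c) *For every holomorphic Banach vector bundle $E\to\Omega$ with fiber $Z$, the bundle $E\oplus(\Omega\times\ell_1(Z))$ is holomorphically trivial.*

(d) *If $\Omega$ is connected, then it is the domain of existence of a holomorphic function.*

*In particular,* (a)–(c) *hold on every bounded symmetric domain in a separable Banach space.*

In § 2 we define the *Nehari property* of a Banach space. Theorem 1.2 is the combination of the next two theorems, which also contain Theorem 1.1.

**Theorem 1.3.** *The following spaces have the Nehari property:* (a) *C\*-algebras,* (b) *JB\*-triples,* (c) *preduals of von Neumann algebras,* (d) *spaces with the bounded approximation property.*

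**Theorem 1.4.** *Statements* (a)–(d) *of Theorem 1.2 hold in every separable Banach space with the Nehari property.*

The proof of Theorem 1.3 uses the holomorphic martingales of Varopoulos [V], together with two devices of prediction theory: wandering vectors (Helson–Lowdenslager) and a Neumann series (Wiener–Masani). Its antecedents are the operator valued Nehari theorem and the factorization theorem of Haagerup and Pisier [HP]. What we need beyond them is control by finitely many test elements, chosen independently of the martingales.

In Theorem 1.4 we replace finite rank operators by holomorphic families of analytic functionals. The exhaustion and the use of Hartogs domains are modelled on Lempert's [L1, L2]. Dimension shifting and the gluing of resolutions follow Patyi [P1, P2] and Leiterer [Lt]. For background see [M].

## 2. THE NEHARI PROPERTY.

This section introduces the hypothesis of Theorem 1.4.

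Let $\zeta_t$ be complex Brownian motion, with its completed filtration $\mathcal F_t$. All random variables are $\mathcal F_\infty$-measurable. For a stopping time $\sigma\le\infty$ let $\mathbb E_\sigma$ be the conditional expectation, and $\mathcal H_\sigma\subset L^2$ the space of Itô integrals $\int_\sigma^\infty\phi\,d\zeta$. Martingale representation gives
$$L^2=L^2(\mathcal F_\sigma)\oplus\mathcal H_\sigma\oplus\overline{\mathcal H_\sigma}.$$
Call the elements of $L^2(\mathcal F_\sigma)\oplus\mathcal H_\sigma$ *$\sigma$-holomorphic*, or *holomorphic* if $\sigma=0$. For variables with values in a finite dimensional space these terms refer to the coordinates. We use the following standard facts, where $\tau\ge\sigma$ is another stopping time.

(i) The three summands are $L^\infty(\mathcal F_\sigma)$-modules, invariant under $\mathbb E_\tau$. The projections onto them are bounded on $L^p$, $1<p<\infty$, uniformly in $\sigma$, by the Burkholder–Davis–Gundy inequalities.

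(ii) If $f,g$ are $\sigma$-holomorphic, and either both are in $L^4$ or one is bounded, then $fg$ is $\sigma$-holomorphic and $\mathbb E_\sigma(fg)=\mathbb E_\sigma f\,\mathbb E_\sigma g$. If $f$ is holomorphic with bounded real part, then $e^f$ is holomorphic. Both follow from Itô's formula.

(iii) The algebra $\mathcal A=\mathcal H_\sigma\cap L^\infty(\mathcal F_\tau)$ is dense in $\mathcal H_\sigma\cap L^2(\mathcal F_\tau)$, and $L^\infty(\mathcal F_\sigma)+\mathcal A+\overline{\mathcal A}$ is weak\* dense in $L^\infty(\mathcal F_\tau)$. To see this, stop the Itô integrals when they become large.

A function holomorphic near the closed unit disc, evaluated where $\zeta_t$ leaves the disc, is a bounded holomorphic variable.

**Definition.** A Banach space $X$ has the *Nehari property* with constant $C$ if for every finite dimensional $F\subset X$ and every $R>0$ there are a finite dimensional subspace $G\supset F$ and a closed subspace $Y$ of finite codimension, with quotient map $\pi:X\to X/Y$, such that
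$$|\mathbb E\,\xi(x)|\le C$$
for all random variables $x,w,\xi$ of the following kind:

- $x$ is $F$-valued and $\|x\|\le R$;
- $w$ is $X/Y$-valued and holomorphic, and $\|w-\pi x\|\le1$;
- $\xi$ is $G^*$-valued and holomorphic, $\|\xi\|\le1$, and $\mathbb E\xi=0$.

**Proposition 2.1.** *The Nehari property passes to isomorphic spaces, to complemented subspaces, and from $X^{**}$ to $X$.*

*Proof.* The first assertion follows by rescaling. For the others let $X\subset X_1$, and let $G_1,Y_1$ serve for $F,R$ in $X_1$. A projection, or the principle of local reflexivity, gives an operator $P:G_1\to X$ that fixes $F$ and has norm bounded independently of $F,G_1$. Take $G=PG_1$ and $Y=Y_1\cap X$, and apply the inequality in $X_1$ to $\xi\circ P$. ∎

**Proposition 2.2.** *Let $X$ have the Nehari property with constant $C$. Given $F,R$ and $\delta>0$, there are $G,Y$ such that*
$$|\mathbb E\,\xi(x)|\le24C\,\mathbb E\big[(\|w-\pi x\|+\delta)\|\xi\|\big]$$
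*whenever $x$ is $F$-valued with $\|x\|\le R$, and $w,\xi$ are bounded and holomorphic with $\mathbb E\xi=0$.*

*Proof.* Take $G,Y$ for $F,R/\delta$. There is a holomorphic $f$ with $\operatorname{Re}f=\log(\|w-\pi x\|+\delta)$. Replace $x,w,\xi$ by $e^{-f}x,e^{-f}w,e^f\xi$. Then $\|x\|\le R/\delta$ and $\|w-\pi x\|\le1$, and the bound to be proved is $24C\,\mathbb E\|\xi\|$.

We use the usual atomic decomposition. Put $\xi_t=\mathbb E_t\xi$ and $\sigma_k=\inf\{t:\|\xi_t\|\ge2^k\}$ for $k\in\mathbb Z$. Then $\xi=\sum_k(\xi_{\sigma_{k+1}}-\xi_{\sigma_k})$ uniformly. The $k$th term has norm at most $3\cdot2^k$ and vanishes where $\sigma_k=\infty$. By the strong Markov property the definition applies to it conditionally on $\mathcal F_{\sigma_k}$. Hence
$$|\mathbb E\,\xi(x)|\le3C\sum_k2^k\,\mathbb P(\sigma_k<\infty)\le6C\,\mathbb E\sup_t\|\xi_t\|.$$
Doob's $L^2$ inequality for the submartingale $\|\xi_t\|^{1/2}$ finishes the proof. ∎

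## 3. C\*-ALGEBRAS.

Here we prove the central estimate of the paper.

**Theorem 3.1.** *A unital C\*-algebra $A$ has the Nehari property with constant $35$.*

Fix a finite dimensional $F\subset A$. Let $\mathcal P_d$ be the span of the products of at most $d$ factors, each an element of $F$ or the adjoint of one, with $1\in\mathcal P_d$. We first construct approximately wandering vectors.

**Proposition 3.2.** *Given an integer $e\ge1$ and $\delta>0$, put $e'=2e\lceil4/\delta^2\rceil$. Let $A$ be represented on a Hilbert space $K$, and let $\sigma\le\tau$ be stopping times. Suppose that $a,b\in L^2(K)$ satisfy $\mathbb E_\tau\|a\|^2\le2$ and $\mathbb E_\tau\|b\|^2\le2$, and that $\mathbb E_\tau\langle ca,b\rangle$ is $\sigma$-holomorphic for all $c\in\mathcal P_{e'}$.*

*Then there are $a',b'\in L^2(K)$, satisfying the same two bounds, such that the following hold for $c\in\mathcal P_e$ with $\|c\|\le1$, for $u,v\in\{a',b'\}$, and for $\sigma$-holomorphic $\phi\in L^2(\mathcal F_\tau)$.*

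(a) $\mathbb E_\sigma\langle ca',b'\rangle=\mathbb E_\sigma\langle ca,b\rangle$.

(b) $\|(\mathbb E_\tau-\mathbb E_\sigma)\langle cu,v\rangle\|_2\le3\delta$.

(c) *Both $|\mathbb E\langle\bar\phi cu,a-a'\rangle|$ and $|\mathbb E\langle\phi cu,b-b'\rangle|$ are at most $3\delta\|\phi\|_2$.*

*Proof.* Let $\mathcal A$ be as in (iii). For $d\le e'$ define subspaces of $L^2(K)$ by
$$M_d=\overline{\operatorname{span}}\;\mathcal A\,\mathcal P_da,\qquad M_d^+=\overline{\operatorname{span}}\;(L^\infty(\mathcal F_\sigma)+\mathcal A)\,\mathcal P_da.$$
The hypothesis says that $b\perp M_d$. So the vectors
$$a_d=a-P_{M_d}a,\qquad b_d=P_{M_d^+}b$$
both lie in $M_d^+\ominus M_d$.

Let $u$ be either of them. Since $\mathcal Au\subset M_d$, the real function $\mathbb E_\tau\|u\|^2$ annihilates $\mathcal A$ and $\overline{\mathcal A}$. By (iii) it equals $\mathbb E_\sigma\|u\|^2$. This is at most $2$, because both projections commute with $L^\infty(\mathcal F_\sigma)$.

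The projections increase with $d$. Therefore the numbers $\|a_{d+2e}-a_d\|_2^2+\|b_{d+2e}-b_d\|_2^2$, for $d=0,2e,\dots,e'-2e$, have sum at most $4$. Fix $d$ for which this number is at most $\delta^2$, and set
$$a'=a_d,\qquad b'=b_{d+e}.$$
For $v=a'$ or $b'$ let $\tilde v=a_{d+2e}$ or $b_{d+2e}$, respectively. Then $\|v-\tilde v\|_2\le\delta$ and $\tilde v\perp M_{d+2e}$.

(a) Let $\psi\in L^\infty(\mathcal F_\sigma)$. We have $\psi ca'\in M^+_{d+e}$ and $\psi c(a-a')\in M_{d+e}$. Thus $\mathbb E\langle\psi ca',b'\rangle=\mathbb E\langle\psi ca',b\rangle=\mathbb E\langle\psi ca,b\rangle$.

(b) As $\mathcal Acu\subset M_{d+2e}$, the bounded function $\mathbb E_\tau\langle cu,\tilde v\rangle$ annihilates $\mathcal A$, and so is $\sigma$-holomorphic. Its $L^2$ distance from $h=\mathbb E_\tau\langle cu,v\rangle$ is at most $\sqrt2\,\delta$. This bounds the component of $h$ in $\overline{\mathcal H_\sigma}$. The same argument for $\bar h=\mathbb E_\tau\langle c^*v,u\rangle$ bounds the component in $\mathcal H_\sigma$.

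(c) By density we may take $\phi\in L^\infty(\mathcal F_\sigma)+\mathcal A$. The vector $\phi c^*(a-a')$ has norm at most $\sqrt8\,\|\phi\|_2$ and is orthogonal to $\tilde u$. This gives the first estimate. The vector $\phi cu\in M^+_{d+2e}$ has norm at most $\sqrt2\,\|\phi\|_2$ and is orthogonal to $b-b_{d+2e}$. This gives the second. ∎

*Proof of Theorem 3.1.* After rescaling we must find $G,Y$ such that $\|x\|\le R$ and $\|w-\pi x\|\le1/10$ imply $\operatorname{Re}\mathbb E\,\xi(x)\ge-7/2$. Whatever $Y$ is chosen, a continuous selection provides an $A$-valued variable $y$ with
$$\|y\|\le1/8,\qquad\pi(x+y)=w.$$

We shall cut the martingale of $x$ into a bounded number of pieces, and attach to each piece a quadratic form whose entries are polynomials of bounded degree. The hypothesis on $w$ will make these forms positive, and the hypothesis on $\xi$ will let us compare consecutive ones.

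*Step 1. Stopping times.* Let $\tau_0=0$, and let $\tau_{j+1}$ be the first time $t\ge\tau_j$ at which $\|\mathbb E_tx-\mathbb E_{\tau_j}x\|=1/8$, or $\infty$ if there is none. For the rest of this proof abbreviate $\mathbb E_{\tau_j}$ to $\mathbb E_j$, and put $x_j=\mathbb E_jx$.

Martingale increments are orthogonal for a Euclidean norm on $F$. So $\mathbb P(\tau_n<\infty)\le C(F,R)/n$. Fix $n$, depending only on $F,R$, with $2R\,\mathbb P(\tau_n<\infty)\le1$. Then
$$|\mathbb E\,\xi(x)-\mathbb E\,\xi(x_n)|\le1.\tag{3.1}$$
Also fix $k$ with $30n2^{-k}\le1$.

*Step 2. A backward recursion.* By a *matrix* we mean a random $2\times2$ matrix with entries in some $\mathcal P_d$, whose scalar coefficients lie in every $L^p$, $p<\infty$. Let $\Pi_j$ project the coefficients of the first row to $\mathcal H_{\tau_j}$, and those of the second row to $\overline{\mathcal H_{\tau_j}}$. It is an orthogonal projection for the $M_2(A)$-valued inner product $\mathbb E_j(U^*U')$. Hence it is a contraction for the norm
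$$|U|_j=\operatorname{ess\,sup}\|\mathbb E_j(U^*U)\|^{1/2}.$$
For $c\in A$ put $J(c)=\begin{pmatrix}0&c^*\\c&0\end{pmatrix}$. Starting with $W_n=1$, define for $j=n-1,\dots,0$
$$V_j=W_{j+1}+J(x_{j+1}-x_j),\qquad D_jU=\Pi_j((1-V_j)U),$$
$$Z_j=\sum_{i<k}D_j^i1,\qquad W_j=\mathbb E_j(Z_j^*V_jZ_j).$$
The matrices $V_j,Z_j$ are $\mathcal F_{\tau_{j+1}}$-measurable, and
$$\Pi_jZ_j=Z_j-1,\qquad\Pi_j(V_jZ_j)=-D_j^k1.\tag{3.2}$$
Put $U_j=Z_{n-1}\cdots Z_j$.

There is an $e$, depending only on $n,k$, such that $\mathcal P_e$ contains the entries of all products of at most four of the matrices $W_j,V_j,Z_j,U_j,D_j^k1$ and their adjoints. By (i) the coefficients of these products are bounded in each $L^p$ by constants independent of $x$.

Call a matrix $U$ *$j$-admissible* if $U-1$ is in the range of $\Pi_j$. By (i), both $Z_j$ and $U_j=Z_j+(U_{j+1}-1)Z_j$ are $j$-admissible, where $U_n=1$. If $U$ has rows $r_1,r_2$, then $U^*J(c)U=r_2^*cr_1+r_1^*c^*r_2$. So (ii) shows, for $j$-admissible $U$ and bounded $\tau_j$-holomorphic $c$, that
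$$\mathbb E_j(U^*J(c)U)=J(\mathbb E_jc).\tag{3.3}$$
Set $Q_j=W_j+J(x_j)$. Taking $c=x_j$ in (3.3) gives $Q_j=\mathbb E_j(Z_j^*Q_{j+1}Z_j)$, and therefore
$$Q_j=\mathbb E_j\big(U_j^*(1+J(x))U_j\big).\tag{3.4}$$

*Step 3. The choice of $Y$.* By compactness there is a finite set of states $\omega$ of $M_2(A)$ with this property: if $W\in M_2(\mathcal P_e)$ is self-adjoint, $\|W\|\le2$, and $\omega(W)\ge3/4$ for all these $\omega$, then $W\ge5/8$. Let $Y$ be the common kernel of the functionals $c\mapsto\omega(r_2^*cr_1)$, where $r_1,r_2$ are rows with entries in $\mathcal P_e$. It has finite codimension.

These functionals take holomorphic values on $x+y$. Thus (3.3) remains true for $U=U_j$ and $c=x+y$ after $\omega$ is applied to both sides. As $\mathbb E_j(U_j^*U_j)\ge1$, formula (3.4) yields
$$\omega(W_j)=\omega\big(\mathbb E_j(U_j^*(1-J(y))U_j)\big)+\omega(J(\mathbb E_jy))\ge\tfrac78-\tfrac18=\tfrac34.\tag{3.5}$$

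We claim that
$$5/8\le W_j\le1+(n-j)2^{1-k}\le9/8.$$
Assume this for $j+1$. Then $\|1-V_j\|\le1/2$, whence
$$|Z_j-1|_j\le1,\qquad|D_j^k1|_j\le2^{-k}.\tag{3.6}$$
Expand $\mathbb E_jV_j$ using $1=Z_j-(Z_j-1)$. By (3.2) and (3.6) each cross term has norm at most $2^{-k}$, and so
$$0\le W_j\le\mathbb E_jV_j+2^{1-k}=\mathbb E_jW_{j+1}+2^{1-k}.$$
The lower bound now follows from (3.5), and the claim is proved.

*Step 4. The choice of $G$.* Let $\delta>0$ be small, to be fixed below. Put $e_0=e$ and $e_{j+1}=e_j'$, in the notation of Proposition 3.2, and let $G=\mathcal P_{e_n}$.

Choose finitely many $\eta_i$ in the unit ball of $G^*$ whose convex hull contains half that ball. Write $\mathbb E_n\xi=\sum\phi_i\eta_i$, with $\mathcal F_{\tau_n}$-measurable $\phi_i\ge0$ of sum $2$. By the Hahn–Banach theorem and the GNS construction, $\eta_i(c)=\langle cp_i,q_i\rangle$ for vectors $p_i,q_i$ of norm at most one in a representation $K_i$ of $A$. In $K=\bigoplus K_i$ put $a_n=(\sqrt{\phi_i}\,p_i)$ and $b_n=(\sqrt{\phi_i}\,q_i)$.

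Apply Proposition 3.2 successively, with $\sigma=\tau_j$ and $\tau=\tau_{j+1}$, for $j=n-1,\dots,0$. We obtain pairs $v_j=(a_j,b_j)\in L^2(K\oplus K)$ with $\|v_j\|_2\le2$ and
$$\mathbb E_j\langle ca_j,b_j\rangle=\mathbb E_j\,\xi(c),\qquad c\in\mathcal P_{e_j}.\tag{3.7}$$

*Step 5. Comparison of the forms.* Fix $j<n$. Write $v=v_{j+1}$ and $v'=v_j$, drop the index from $V,Z,D,\Pi$, and put $u=Zv'$. The constants in $O(\cdot)$ below depend only on $F,R,n,k$.

If $U$ is an $\mathcal F_{\tau_{j+1}}$-measurable matrix over $\mathcal P_e$ whose coefficients are $O(1)$ in $L^2$, then Proposition 3.2(b) gives
$$\mathbb E\langle Uv',v'\rangle=\mathbb E\langle(\mathbb E_jU)v',v'\rangle+O(\delta).\tag{3.8}$$
Together with (3.6), this shows for small $\delta$ that
$$\mathbb E\langle Vu,u\rangle=\mathbb E\langle W_jv',v'\rangle+O(\delta),\qquad\|u\|_2\le5,$$
$$\|(D^k1)v'\|_2\le2^{1-k}+O(\sqrt\delta).$$

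Put $T=(1-\Pi)(VZ)$, so that $Vu=Tv'-(D^k1)v'$. The coefficients of the second row of $T$, and the conjugates of those of the first row, are $\tau_j$-holomorphic. So Proposition 3.2(c) gives $\mathbb E\langle Tv',v-v'\rangle=O(\delta)$. Since $\mathbb E_j((Z-1)^*T)=0$, formula (3.8) gives $\mathbb E\langle Tv',u-v'\rangle=O(\delta)$ as well.

As $V\ge0$ and $\|v-u\|_2\le7$, we conclude that
$$\mathbb E\langle Vv,v\rangle\ge\mathbb E\langle Vu,u\rangle+2\operatorname{Re}\mathbb E\langle Vu,v-u\rangle\ge\mathbb E\langle W_jv',v'\rangle-28\cdot2^{-k}-O(\sqrt\delta).$$
Fix $\delta$ so that the total error is at most $30\cdot2^{-k}$. This choice does not depend on $x,w,\xi$.

By (3.7), both $\mathbb E\langle J(x_j)v,v\rangle$ and $\mathbb E\langle J(x_j)v',v'\rangle$ equal $2\operatorname{Re}\mathbb E\,\xi(x_j)$. Adding this number to both sides gives
$$\mathbb E\langle Q_{j+1}v_{j+1},v_{j+1}\rangle\ge\mathbb E\langle Q_jv_j,v_j\rangle-30\cdot2^{-k}.$$
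Sum over $j$. Since $W_0\ge0$ and $\mathbb E\xi=0$, we get
$$4+2\operatorname{Re}\mathbb E\,\xi(x_n)\ge\mathbb E\langle Q_nv_n,v_n\rangle\ge\mathbb E\langle W_0v_0,v_0\rangle-1\ge-1.$$
With (3.1) this gives $\operatorname{Re}\mathbb E\,\xi(x)\ge-7/2$. ∎

## 4. PREDUALS.

For preduals a shorter argument is available, because the algebra structure is now on the side of $\xi$.

**Theorem 4.1.** *The predual $M_*$ of a von Neumann algebra $M$ has the Nehari property with constant $5$.*

*Proof.* Suppose that this fails for some $F,R$. For each pair $i=(G,Y)$ choose $x_i,w_i,\xi_i$ as in the definition with $|\mathbb E\,\xi_i(x_i)|>5$. We take limits along an ultrafilter for which $G$ increases and $Y$ decreases cofinally.

Let $\mathcal L$ be the tracial ultrapower of $(L^\infty,\mathbb E)$, an abelian von Neumann algebra with trace $\mathbb E$. Families bounded in $L^4$ represent elements of $L^2(\mathcal L)$. By (i), the projection onto $\mathcal H_0$ therefore induces an orthogonal projection $P$ on $L^2(\mathcal L)$. By (ii), the $f\in\mathcal L$ with $f=\mathbb Ef+Pf$ form a weak\* closed algebra $\mathcal B$, on which $\mathbb E$ is multiplicative.

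The $x_i$ define an element $x\in\mathcal L\otimes F$. The $\xi_i$ define a contraction $M_*\to\mathcal B$, that is, an element $\xi$ of the unit ball of $\mathcal L\,\overline\otimes\,M$ with matrix coefficients in $\mathcal B$. We have $\mathbb E\xi=0$ and $|\mathbb E\,\xi(x)|\ge5$.

Let $M$ act on $K$. Expansion in an orthonormal basis of $K$ shows that the powers of $\xi$ also have coefficients in $\mathcal B$, of mean zero. Put
$$T=(1+\xi/2)(1-\xi/2)^{-1},\qquad W=\operatorname{Re}T\ge0.$$
Then $T=(\mathbb E+2P)W$ coefficientwise.

By Kaplansky's density theorem $W$ is a strong limit of finite sums $W_\nu=\sum p_l\otimes m_l$, with orthogonal projections $p_l$ and $m_l\ge0$. The function $T_\nu=(\mathbb E+2P)W_\nu$ takes values in the span of the $m_l$ and has real part $W_\nu$. Moreover $T_\nu h\to Th$ for $h$ in the algebraic tensor product $\mathcal L\otimes K$. The resolvents $(1+T_\nu)^{-1}$ are contractions, and
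$$\big((1+T_\nu)^{-1}-(1+T)^{-1}\big)(1+T)h=(1+T_\nu)^{-1}(T-T_\nu)h\to0.$$
So the Cayley transforms $C(T_\nu)=1-2(1+T_\nu)^{-1}$, which are contractions, converge strongly to $C(T)=\xi/2$. Fix $\nu$ with $|\mathbb E\,C(T_\nu)(x-\mathbb Ex)|>2.4$.

Represent the $p_l$ by indicator functions. Then $T_\nu$ is represented by an $L^4$-bounded family of holomorphic variables with nonnegative real part, valued in the span of the $m_l$. Stop their martingales when the norm reaches a large number $L$. This preserves positivity of the real part, and changes the variables only on sets of uniformly small probability. On $\{\operatorname{Re}T\ge0,\ \|T\|\le L\}$ the map $C$ is a uniform limit of polynomials, by a Neumann series.

We thus obtain holomorphic variables $\eta_i$, with values in one finite dimensional subspace of $M$, such that
$$\|\eta_i\|\le1.1,\qquad\lim_i|\mathbb E\,\eta_i(x_i-\mathbb Ex_i)|>2.3.$$
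Once this subspace annihilates $Y$, we have $\mathbb E\,\eta_i(w_i-\mathbb Ew_i)=0$ by (ii). Hence $|\mathbb E\,\eta_i(x_i-\mathbb Ex_i)|\le2.2$, a contradiction. ∎

## 5. FAMILIES OF ANALYTIC FUNCTIONALS.

This section builds our substitute for the projections of a basis. From here through § 8, $X$ is separable and has the Nehari property. Fix finite dimensional subspaces $0=F_0\subset F_1\subset\cdots$ with dense union, and for $N\ge1$ put
$$d_N(x)=\operatorname{dist}(x,F_N)+1/N.$$

**Theorem 5.1.** *There is a $\lambda\ge1$ such that for every $N$ one can find a finite dimensional $G_N\supset F_N$, a constant $A_N$, and linear functionals $\mu^N_x$, $\|x\|<N$, on the polynomials on $G_N$, with the following properties.*

(a) *$\mu_x^N(1)=1$, and $\mu_x^N(p)$ is holomorphic in $x$ for each $p$.*

(b) *$|\mu_x^N(p)|\le A_N\sup_{\Delta_N(x)}|p|$, where $\Delta_N(x)=\{z\in G_N:\|z-x\|\le\lambda d_N(x)\}$.*

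*Proof.* Take $G=G_N$ and $Y$ from Proposition 2.2 for $F_N$, $R=2N$ and $\delta=1/N$. Let $C_1=24C$. On the finite dimensional space $(X/Y)\times G^*$ consider the continuous function
$$h(w,\eta)=\min_{z\in F_N,\ \|z\|\le2N}\big[\operatorname{Re}\eta(z)+C_1(\|w-\pi z\|+\delta)\|\eta\|\big].$$
Let $\Phi(w,\eta)$ be the infimum of the boundary means of $h$ over closed analytic discs with center $(w,\eta)$. Then $\Phi\le h$. Proposition 2.2, applied with a measurable choice of the minimizer $z$, gives $\Phi(w,0)\ge0$. By Poletsky's theorem [Po] on disc envelopes, $\Phi$ is plurisubharmonic.

Use Euclidean coordinates. The constant $1$ is square integrable on $\{\eta=0\}$ against the weight $e^{-2\Phi-|w|^2}$. The Ohsawa–Takegoshi theorem for linear subspaces of $\mathbb C^n$ [O] extends it to an entire function $H$ with
$$H(w,0)=1,\qquad\int|H|^2e^{-2\Phi-|w|^2}(1+|w|^2+|\eta|^2)^{-m}<\infty$$
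for some $m$.

Let $\|x\|<N$, and let $z\in F_N$ be a point nearest to $x$, so that $\|z\|\le2N$. For $\|w'-\pi x\|\le\delta$ and $\|\eta'-\eta\|\le1$ we have
$$h(w',\eta')\le\operatorname{Re}\eta(z)+2C_1d_N(x)\|\eta\|+\text{const}.$$
Apply the mean value inequality, and absorb the polynomial factor using $d_N\ge\delta$. This gives
$$|H(\pi x,\eta)|\le A\exp\big(\operatorname{Re}\eta(z)+3C_1d_N(x)\|\eta\|\big),\tag{5.1}$$
with $A$ independent of $x$ and $\eta$. Define
$$\mu_x^N(p)=p(\partial_\eta)H(\pi x,\eta)\big|_{\eta=0}.$$
Then (a) holds.

By the Pólya–Ehrenpreis–Martineau theorem [H, Thm. 4.5.3], an entire function $g$ on $G^*$ with $|g|\le e^{\|\eta\|}$ is the Laplace transform of an analytic functional carried by the unit ball of $G$. Thus $|p(\partial)g(0)|\le A'\sup_{\|u\|\le2}|p(u)|$. The Banach–Steinhaus theorem makes $A'$ independent of $g$. After a translation and a dilation, (5.1) yields (b) with $\lambda=6C_1+1$. ∎

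By (b), $\mu_x^N$ is represented by a measure on the convex set $\Delta_N(x)$, of total variation at most $A_N$. It therefore acts on Banach valued functions holomorphic near $\Delta_N(x)$. Polynomial approximation shows that this action does not depend on the measure chosen.

**Proposition 5.2.** *Let $\Gamma\subset G_N$ be convex open, and $O\subset\{\|x\|<N\}$ open. Suppose that the sets $\Delta_N(x)$, $x\in O$, lie in one compact subset of $\Gamma$. If $g:\Gamma\times O\to Z$ is bounded and holomorphic, then so is $x\mapsto\mu_x^N(g(\cdot,x))$.*

*Proof.* Regard $g$ as a holomorphic map $\Gamma\to H^\infty(O,Z)$. Approximate it by polynomials, uniformly on that compact set, and apply Theorem 5.1. ∎

## 6. EXHAUSTION.

Let $\Omega\subset X$ be pseudoconvex open. We now exhaust $\Omega$ by sets on which the carriers $\Delta_N(x)$ are small. This section uses only the separability of $X$.

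**Proposition 6.1.** *Every locally bounded $u:\Omega\to[0,\infty)$ lies below a continuous plurisubharmonic function.*

*Proof.* Lempert [L1] proved this in spaces with an unconditional basis, and we reduce to $c_0$. Define
$$\Theta(x)=\big(1/\operatorname{dist}(x,X\setminus\Omega),\ \operatorname{dist}(x,F_0),\ \operatorname{dist}(x,F_1),\dots\big).$$
This is a continuous map $\Omega\to c_0$, and the logarithm of each coordinate is plurisubharmonic or identically $-\infty$.

For $a\in c_0$ the set $\{x:\Theta(x)\le|a|\text{ coordinatewise}\}$ is compact. Let $U(a)$ be the supremum of $u$ on it, or $0$ if it is empty. Then $U$ is locally bounded, because a convergent sequence in $c_0$ has a majorant in $c_0$.

Lempert's theorem gives a continuous plurisubharmonic $\Psi\ge U$ on $c_0$. By averaging we may assume that $\Psi$ is invariant under rotations of the coordinates. On each $\mathbb C^n$ it is then a convex increasing function of the $\log|a_i|$. So $\Psi(\Theta_1,\dots,\Theta_n,0,\dots)$ is plurisubharmonic on $\Omega$. These functions converge uniformly on compact sets to the continuous function $\Psi\circ\Theta\ge u$. ∎

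Given an open covering of $\Omega$, choose by Proposition 6.1 a continuous plurisubharmonic $\psi\ge0$ such that each ball $B(p,10e^{-\psi(p)})$ lies in a member of the covering. Let $\alpha(x)$ be the distance from $(x,0)$ to the complement of the pseudoconvex set $\{(x,t)\in\Omega\times\mathbb C:|t|<e^{-\psi(x)}\}$, measured in the norm $\|x\|/100+|t|$. Then $-\log\alpha$ is plurisubharmonic, $\alpha$ is Lipschitz with constant $1/100$, and
$$0<\alpha\le\min\big(e^{-\psi},\ \operatorname{dist}(\cdot,X\setminus\Omega)/100\big).$$
We call $\alpha$ a *radius function* for the covering, and put
$$B_p(s)=B(p,s\alpha(p)),\qquad\gamma_N(x)=\max\Big(\frac{\|x\|}N,\frac{d_N(x)}{\alpha(x)}\Big),\qquad\Omega_N(s)=\{\gamma_N<s\}.$$

The functions $\gamma_N$ are continuous and plurisubharmonic, and they decrease to $0$. So for fixed $s>0$ the sets $\Omega_N(s)$ are pseudoconvex and increase to $\Omega$. The sets $\{\gamma_N\le s\}$ meet finite dimensional subspaces in compact sets. Also, $\beta=\gamma_N$ satisfies
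$$\beta(x')\le2(\beta(x)+s)\quad\text{if }\beta(x)\le1,\ s\le1,\ \|x'-x\|\le s\alpha(x).\tag{6.1}$$
We call any continuous plurisubharmonic $\beta\ge\gamma_N$ with property (6.1) a *gauge* of level $N$. Another example is $\max(\gamma_N(x),\|x-p\|/\alpha(p))$, for fixed $p\in\Omega$.

**Proposition 6.2.** *For each $N$ there is a linear map $\ell:X\to\mathbb C^m$ with the following property. If $s\le1/10$, $x,x'\in\Omega_N(s)$ and $\|\ell(x-x')\|_\infty\le1/N$, then $x'\in B_x(10s)$. In particular, finitely many balls $B_x(10s)$, $x\in\Omega_N(s)$, cover $\Omega_N(s)$.*

*Proof.* Choose $\ell$ of norm at most one with $\|\ell z\|_\infty\ge\|z\|/2$ on $F_N$. Comparing $x,x'$ with nearest points of $F_N$ gives
$$\|x-x'\|\le3(d_N(x)+d_N(x'))<3s(\alpha(x)+\alpha(x')).$$
Now use the Lipschitz bound for $\alpha$. The last assertion follows because $\ell(\Omega_N(s))$ is bounded. ∎

## 7. BANACH VECTOR BUNDLES.

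In this section we prove vanishing and approximation for a holomorphic Banach vector bundle $E\to\Omega$ with fiber $Z$.

Give $E$ a continuous norm by a partition of unity. We only use radius functions so small that over each $B_p(10)$ there is a trivialization in which this norm is uniformly equivalent to that of $Z$. Put
$$\kappa=1/(200\lambda).$$

Let $G\subset X$ be finite dimensional, $D\subset G\cap\Omega$ relatively open, and $0<c\le1/4$. A *core* of the set $\{(z,v)\in D\times X:\|v\|<c\alpha(z)\}$ is a subset of the form $\{z\in L,\ \|v\|\le c'\alpha(z)\}$, where $L\subset D$ is compact and $c'<c$. Let $\mathcal S(D,c)$ be the space of holomorphic sections $u(z,v)\in E_{z+v}$ over this set that are bounded on cores.

**Proposition 7.1.** *Let $D$ be pseudoconvex.*

(a) *The Čech complex of $\mathcal S(\cdot,c)$ for a covering of $D$ by pseudoconvex open sets is exact in positive degrees.*

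(b) *Let $D_0=\{z\in D:\beta(z)<s\}$ with $\beta$ continuous and plurisubharmonic, and let $c_0\le c$. Each element of $\mathcal S(D_0,c_0)$ can be approximated, uniformly on any core, by elements of $\mathcal S(D,c)$.*

*Proof.* The Hartogs domain $\tilde D=\{(z,t)\in D\times\mathbb C:|t|<c\alpha(z)\}$ is Stein. Let $\tilde E_{(z,t)}$ be the space of bounded holomorphic sections $y\mapsto f(y)\in E_{z+ty}$ over the unit ball $B_X$. The trivializations over the balls $B_p(10)$ have bounded transition functions. They therefore make $\tilde E$ a holomorphic bundle over $\tilde D$ with fiber $H^\infty(B_X,Z)$.

The circle acts on sections of $\tilde E$ through $(t,y)\mapsto(e^{i\theta}t,e^{-i\theta}y)$. If $\tilde u$ is invariant, then $\tilde u(z,t)(v/t)$ is holomorphic and rotation invariant on the annulus $\|v\|<|t|<c\alpha(z)$, and so is independent of $t$. This identifies the invariant sections with $\mathcal S(D,c)$. Averaging over the circle, pointwise in $y$, projects onto the invariant sections and commutes with restriction in $z$.

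Over a finite dimensional Stein manifold a holomorphic Banach bundle is acyclic and is a direct summand of a trivial bundle (Bungart [B], Leiterer [Lt]). In particular its sections satisfy the Oka–Weil theorem. Leray's theorem and averaging now give (a). For (b), note that $\{\beta(z)<s,\ |t|<c_0\alpha(z)\}$ is Runge in $\tilde D$; approximate there and average. ∎

When $G=G_N$ we put
$$(I_Nu)(x)=\mu_x^N\big(z\mapsto u(z,x-z)\big)\in E_x,$$
wherever the function in parentheses is defined near $\Delta_N(x)$. If $u(z,v)=f(z+v)$, then $I_Nu=f$, because $\mu_x^N(1)=1$.

Let $\mathfrak B_N(s)=\{B_p(s):p\in\Omega_N(s)\}$. A cochain is called *bounded* if each of its components is bounded.

**Proposition 7.2.** *Let $q\ge1$ and $0<s\le1$. A bounded $q$-cocycle $f$ of $\mathcal O^E$ on $\mathfrak B_N(s)$ restricts on $\mathfrak B_N(\kappa s)$ to the coboundary of a bounded cochain.*

*Proof.* Cover $D=G_N\cap\Omega_N(s)$ by the sets $D\cap B_p(s/2)$, $p\in\Omega_N(s)$. Then $f(z+v)$ is a cocycle of $\mathcal S(\cdot,s/4)$. By Proposition 7.1(a) it is the coboundary of a cochain $u$.

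For a tuple $P$ of points of $\Omega_N(\kappa s)$ write $B_P(r)=\bigcap_{p\in P}B_p(r)$. If $x\in B_P(\kappa s)$, then $\gamma_N(x)\le4\kappa s$ by (6.1). Thus $\lambda d_N(x)\le s\alpha(x)/50$, and $\Delta_N(x)\subset B_P(s/30)$.

The convex set $\Gamma=G_N\cap B_P(s/20)$ is relatively compact in $D\cap B_P(s/2)$, and $\|x-z\|\le s\alpha(z)/8$ for $z\in\Gamma$. So $u_P(z,x-z)$ is bounded on $\Gamma\times B_P(\kappa s)$. By Proposition 5.2, $I_Nu_P$ is bounded and holomorphic on $B_P(\kappa s)$. As $I_N$ is linear and commutes with restriction, the coboundary of $I_Nu$ is $f$. ∎

**Proposition 7.3.** *Let $\beta$ be a gauge of level $N$, and $0<s\le1$. A bounded holomorphic section $f$ of $E$ over $\{\beta<s\}$ can be approximated, uniformly on $\{\beta<\kappa^2s\}$, by holomorphic sections over $\Omega$ that are bounded on every $\Omega_M(\kappa^2)$.*

*Proof.* We first show, for any $M\ge N$, that $f$ can be approximated uniformly on $\{\beta<\kappa s\}$ by bounded holomorphic sections over $\Omega_M(\kappa)$.

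By (6.1), $f(z+v)$ belongs to $\mathcal S(G_M\cap\{\beta<s/4\},s/8)$. Proposition 7.1(b) gives a $u\in\mathcal S(G_M\cap\Omega,1/4)$ that is within $\varepsilon$ of it on the core
$$\{\beta(z)\le s/50,\ \|v\|\le s\alpha(z)/100\}.$$
For $x\in\Omega_M(\kappa)$ and $z\in\Delta_M(x)$ we have $\|z-x\|\le\alpha(x)/200$ and $\gamma_M(z)\le1/50$. All these pairs $(z,x-z)$ lie in one core, so $I_Mu$ is bounded on $\Omega_M(\kappa)$. It is holomorphic by Proposition 5.2, applied near each point $p$ with $\Gamma=G_M\cap B_p(1/20)$.

If $\beta(x)<\kappa s$, then these pairs lie in the displayed core. Hence $\|I_Mu(x)-f(x)\|\le A_M\varepsilon$, which proves the first assertion.

Apply it with $M=N$ to obtain a section $f_N$. Then apply it repeatedly, with $\beta=\gamma_M$ and $s=\kappa$, to obtain bounded sections $f_{M+1}$ over $\Omega_{M+1}(\kappa)$ such that $\|f_{M+1}-f_M\|\le2^{-M}\varepsilon$ on $\Omega_M(\kappa^2)$. The limit of the $f_M$ is the required section. ∎

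**Theorem 7.4.** (a) *$H^q(\Omega,\mathcal O^E)=0$ for $q\ge1$.*

(b) *$E\oplus(\Omega\times\ell_1(Z))$ is holomorphically trivial.*

*Proof.* (a) Represent a class by a cocycle on a locally finite covering, and shrink the covering. Each point then has a neighborhood on which the finitely many relevant components are defined and bounded. So for a small radius function the class is represented by a bounded cocycle $f$ on $\{B_p(1):p\in\Omega\}$. Proposition 7.2 gives $f=\delta u_N$ on $\mathfrak B_N(\kappa)$, with $u_N$ bounded.

Let $q\ge2$. A second application gives $u_{N+1}-u_N=\delta v_N$ on $\mathfrak B_N(\kappa^2)$. Extend $v_N$ by zero to all other tuples of indices. The cochains $u_N-\delta(v_1+\dots+v_{N-1})$ on $\mathfrak B_N(\kappa^2)$ are compatible, and together they solve $\delta u=f$.

Let $q=1$. Then $u_{N+1}-u_N$ is a holomorphic section of $E$, bounded on $\Omega_N(\kappa/10)$ by Proposition 6.2. Proposition 7.3 gives a global section $g_N$ within $2^{-N}$ of it on $\Omega_N(\kappa^3/10)$. The cochains $u_N-g_1-\dots-g_{N-1}$ converge locally uniformly on each $B_p(\kappa)$, and the limit solves $\delta u=f$.

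(b) Fix a radius function. Given $p\in\Omega$, take $N$ with $\gamma_N(p)<\kappa^2$. The trivialization near $p$ is a bounded section of $\operatorname{Hom}(Z,E)$. Apply Proposition 7.3 to it, with the gauge $\max(\gamma_N(x),\|x-p\|/\alpha(p))$ and $s=1$. We obtain a global section of $\operatorname{Hom}(Z,E)$ that is invertible near $p$ and bounded on every $\Omega_M(\kappa^2)$.

By the Lindelöf property there is a sequence $\sigma_j$ of such sections, at least one of which is invertible at each point. Rescale them so that $\|\sigma_j\|\le2^{-j}$ on $\Omega_j(\kappa^2)$. Together they define a holomorphic, locally split surjection $\Omega\times Z_1\to E$, where $Z_1=\ell_1(Z)$. Its kernel $E'$ is a holomorphic bundle. By (a), applied to $\operatorname{Hom}(E,E')$, the surjection splits globally.

Thus $E$ is the range of a holomorphic family of idempotents $P(x)$ on $Z_1$. The map
$$(e,y_1,y_2,\dots)\mapsto\big(e+(1-P)y_1,\ Py_1+(1-P)y_2,\dots\big)$$
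is an isomorphism of $E\oplus(\Omega\times\ell_1(Z_1))$ onto $\Omega\times\ell_1(Z_1)$. Finally, $\ell_1(Z_1)\cong Z_1$. ∎

## 8. GLUING OF RESOLUTIONS.

We now pass from bundles to sheaves by the method of [P1, P2]. Since the statements there assume a basis, we give the arguments.

We use the terminology of [LP]. An *analytic sheaf* is an $\mathcal O$-module $S$ together with, for every Banach space $Z$, a submodule $\mathbf{Hom}(\mathcal O^Z,S)$ of the sheaf of $\mathcal O$-homomorphisms. These submodules must be stable under composition with holomorphic operator functions, and $\mathbf{Hom}(\mathcal O,S)=S$. Homomorphisms of analytic sheaves are required to respect them. For the sheaves $\mathcal O^{Z'}$ one takes $\mathbf{Hom}(\mathcal O^Z,\mathcal O^{Z'})=\mathcal O^{\operatorname{Hom}(Z,Z')}$, and subsheaves carry the induced structure. A sequence
$$\cdots\to\mathcal O^{Z_2}\to\mathcal O^{Z_1}\to S\to0\tag{8.1}$$
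is a *complete resolution* if $\Gamma(V,\mathbf{Hom}(\mathcal O^Z,\cdot))$ makes it exact for every $Z$ and every pseudoconvex open $V$. The sheaf $S$ is *cohesive* if it has complete resolutions locally.

**Proposition 8.1.** *Let* (8.1) *be a complex of sheaves over $\Omega$. Suppose that each point has a neighborhood such that* (8.1) *is exact on sections over all its pseudoconvex open subsets. Then $S$ is acyclic over $\Omega$, and* (8.1) *is exact on sections over $\Omega$.*

*Consequently, a sequence over $\Omega$ that is locally a complete resolution is a complete resolution.*

*Proof.* Let $K_0=S$, and let $K_n\subset\mathcal O^{Z_n}$ be the kernels. Take a radius function for any covering finer than these neighborhoods. By Proposition 6.2 each $\Omega_M(1/10)$ is a finite union of sets $\Omega_M(1/10)\cap B_p(1)$. Let $\mathfrak U_N$ consist of these sets for $M\le N$, and put $\mathfrak U=\bigcup\mathfrak U_N$.

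Use alternating cochains. For each of these coverings, Theorem 7.4(a) and Leray's theorem show that the $\mathcal O^{Z_n}$ have no higher Čech cohomology. The sequences $0\to K_{n+1}\to\mathcal O^{Z_{n+1}}\to K_n\to0$ are exact on cochains. Hence
$$H^q(\cdot,K_n)\cong H^{q+1}(\cdot,K_{n+1}),\qquad q\ge1.$$
Since $\mathfrak U_N$ is finite, $H^q(\mathfrak U_N,K_n)=0$ for all $q\ge1$ and $n\ge0$. Extension of cochains by zero, as in the proof of Theorem 7.4(a), gives $H^q(\mathfrak U,K_n)=0$ for $q\ge2$. The displayed isomorphism then gives it for $q=1$.

The coverings $\mathfrak U$ are cofinal, so every $K_n$ is acyclic over $\Omega$. This proves the first assertion. For the second, apply the first to the image of (8.1) under $\mathbf{Hom}(\mathcal O^Z,\cdot)$, over each pseudoconvex open subset. ∎

**Proposition 8.2.** *Let $\Omega$ be the union of two pseudoconvex open sets $U_1,U_2$, or of an increasing sequence of pseudoconvex open sets $U_i$. If $S$ has a complete resolution over each $U_i$, then it has one over $\Omega$.*

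*Proof.* Let $\tau_i:\mathcal O^{Z_i}\to S|U_i$ be the last map of the $i$th resolution. Over $U_i\cap U_{i+1}$, completeness gives holomorphic operator functions $A_i,B_i$ with $\tau_iA_i=\tau_{i+1}$ and $\tau_{i+1}B_i=\tau_i$.

Let $Z$ be the $\ell_1$-sum of the $Z_i$, and let $\sigma_i:\mathcal O^Z\to S|U_i$ be $\tau_i$ composed with the $i$th projection. Let $C_i$ act on $Z_i\oplus Z_{i+1}$ as
$$\begin{pmatrix}1&A_i\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-B_i&1\end{pmatrix},$$
and as the identity on the other summands. Then $\sigma_iC_i=\sigma_{i+1}$. The products $C_i\cdots C_{j-1}$ are the transition functions of a bundle $E\to\Omega$, and the $\sigma_i$ define a homomorphism $\mathcal O^E\to S$.

Add a trivial summand, mapped to zero. By Theorem 7.4(b) we obtain a homomorphism $\tau:\mathcal O^{Z'}\to S$ over $\Omega$ whose restriction to $U_i$ is isomorphic to $(\tau_i,0):\mathcal O^{Z_i}\oplus\mathcal O^{Y_i}\to S$, for some Banach space $Y_i$. So $\operatorname{Ker}\tau|U_i\cong\operatorname{Ker}\tau_i\oplus\mathcal O^{Y_i}$ has a complete resolution.

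We can therefore repeat the construction with $\operatorname{Ker}\tau$, and so on. Splicing gives a sequence (8.1) over $\Omega$ that is a complete resolution over each $U_i$. Proposition 8.1 now applies. ∎

## 9. THE PROOFS OF THEOREMS 1.2, 1.3, AND 1.4.

It remains to assemble the results above.

*Proof of Theorem 1.3.* (a) A C\*-algebra is complemented in its unitization. Apply Theorem 3.1 and Proposition 2.1.

(b) The bidual of a JB\*-triple $X$ is a JBW\*-triple (Dineen [D]). The predual of a JBW\*-triple is isomorphic to a complemented subspace of the predual of a von Neumann algebra (Chu–Iochum [CI]). So $X^{**}$ is isomorphic to a complemented subspace of a von Neumann algebra. Apply (a) and Proposition 2.1.

(c) This is Theorem 4.1.

(d) There is a $C$ such that every finite dimensional $F$ is fixed pointwise by a finite rank operator $T$ with $\|T\|\le C$. Take $G=TX$ and $Y=\operatorname{Ker}T$. Then $\mathbb E\,\xi(Tw)=0$ by (ii), and $\|x-Tw\|\le C$. ∎

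*Proof of Theorem 1.4.* (a) Choose a radius function such that $S$ has a complete resolution over every $B_p(1)$. Fix $N$, and take $\ell$ from Proposition 6.2. For an open box $Q\subset\mathbb C^m=\mathbb R^{2m}$ the set $\Omega_N(1/10)\cap\ell^{-1}(Q)$ is pseudoconvex. If $Q$ is small, then this set lies in some $B_p(1)$, and $S$ has a complete resolution over it.

A bounded open box is the union of two overlapping boxes in which a longest side has been shortened by the factor $2/3$. So finitely many applications of Proposition 8.2 give a complete resolution over $\Omega_N(1/10)$. These sets increase to $\Omega$, and one more application gives a complete resolution over $\Omega$.

(b) This follows from (a) and Proposition 8.1.

(c) This is Theorem 7.4(b).

(d) We may assume that $T=X\setminus\Omega$ is not empty. Define $L(x):\ell_\infty(T,X^*)\to\ell_\infty(T)$ by
$$(L(x)g)_a=\frac{g_a(x-a)}{1+\|a\|},\qquad a\in T.$$
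For fixed $x\in\Omega$ the ratios $\|x-a\|/(1+\|a\|)$ are bounded away from zero. Norming functionals for the vectors $x-a$ therefore give a bounded right inverse of $L(x)$. So $\operatorname{Ker}L$ is a holomorphic bundle over $\Omega$, and the equation $L(x)g(x)=1$ has local holomorphic solutions. By Theorem 7.4(a) it has a global one. This solution satisfies
$$\|g(x)\|\ge1/\operatorname{dist}(x,T).$$
The open sets $\{\|g\|<j\}$ increase to $\Omega$, and the $\mathcal O(\Omega)$-hull of the $j$th set has distance at least $1/j$ from $T$. In a separable Banach space, the existence of an increasing open covering whose hulls have positive distance from the complement characterizes domains of existence [M, Thm. 11.4]. ∎

*Proof of Theorem 1.2.* Combine Theorems 1.3 and 1.4. For the last assertion, Kaup's theorem [K] shows that a bounded symmetric domain is biholomorphic to the unit ball of a JB\*-triple, which is separable if the domain is. ∎

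## 10. DISCUSSION.

We close with some remarks on the hypotheses.

Separability cannot be omitted from Theorem 1.2. Josefson's counterexample to the Levi problem [J] lies in the commutative C\*-algebra $c_0(\Gamma)$, with $\Gamma$ uncountable.

The Nehari property has a consequence in one variable. Let $X$ have it, and let $f$ be a holomorphic map from the unit disc into $X$ with relatively compact range. Approximate the boundary values of $f$ within $\varepsilon$ by a bounded function $x$ with values in a finite dimensional $F$. By Proposition 2.2 and $H^1$ duality, $x$ is within $48C\varepsilon$ of $H^\infty\otimes G$. So $f$ is a uniform limit of elements of $H^\infty\otimes X$, and this holds in particular when $X$ is any C\*-algebra.

If such approximation held in all Banach spaces, then $H^\infty$ would have the approximation property. Liu and Shen [LS] have recently shown that it does not. Thus some Banach spaces lack the Nehari property, and Theorem 3.1 depends on the algebra structure.

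We do not know whether the approximation property alone implies Theorems A and B.
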